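# Blowup and lifespan of all small solutions of quasilinear wave equations in two and three space dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the equations $\partial_t^2u-\Delta u=\sum\gamma^{ij}(\partial u)\partial_{ij}u$ in two or three space dimensions which violate a null condition. We prove that all nonzero, sufficiently small, compactly supported data lead to blowup in finite time. The lifespan is asymptotic to the one predicted by the radiation field, uniformly in the data, and the blowup is geometric. No nondegeneracy assumption is made. This proves Hörmander's conjecture on the lifespan, its cubic analogue, and John's conjecture on small data blowup for these equations.

## Introduction

Let $n=2$ or $3$, and set
$$m=\tfrac{n-1}2,\quad x_0=t,\quad r=|x|,\quad \omega=x/r,\quad \sigma=r-t,\quad \hat\omega=(-1,\omega).$$
We consider the Cauchy problem
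$$\Box u\equiv\partial_t^2u-\Delta u=\sum_{i,j=0}^n\gamma^{ij}(\partial u)\,\partial_{ij}u,\qquad (u,u_t)|_{t=0}=D=(u_0,u_1),\tag{0.1}$$
where $\gamma$ is smooth and symmetric, and $\gamma(0)=0$. The data are smooth and supported in $\{|x|\le M\}$, with $M$ fixed. We put $|D|_p^2=\|u_0\|_{H^{p+1}}^2+\|u_1\|_{H^p}^2$, and denote by $T=T(D)$ the lifespan of the smooth solution.

Define $g_1,g_2$ by
$$\sum\gamma^{ij}(z\hat\omega)\hat\omega_i\hat\omega_j=g_1(\omega)z+g_2(\omega)z^2+O(z^3).$$
Small solutions are global if $n=3$ and $g_1\equiv0$ (Christodoulou [7], Klainerman [16]), and if $n=2$ and $g_1\equiv g_2\equiv0$ (Alinhac [5]). Three cases remain:

- **(A)** $n=2$, $g_1\not\equiv0$. We set $d=1$, $\theta(t)=t^{1/2}$.
- **(B)** $n=3$, $g_1\not\equiv0$. We set $d=1$, $\theta(t)=\frac12\log t$.
- **(C)** $n=2$, $g_1\equiv0$, $g_2\not\equiv0$. We set $d=2$, $\theta(t)=\frac12\log t$.

In each case we write $g=g_d$. The free wave with data $D$ behaves like $r^{-m}F(\sigma,\omega)$ near the light cone. With $\mathcal R$ the Radon transform and $F_0=\mathcal Ru_1-\partial_s\mathcal Ru_0$, the radiation field $F$ is
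$$F=\frac1{2\sqrt2\,\pi}\int_\sigma^\infty\frac{F_0(s,\omega)}{\sqrt{s-\sigma}}\,ds\quad(n=2),\qquad F=\frac{F_0}{4\pi}\quad(n=3).\tag{0.2}$$
We set
$$b(D)=\max_{\sigma,\omega}\Big(-\partial_\sigma\big[g(\omega)(\partial_\sigma F)^d\big]\Big).\tag{0.3}$$
For fixed $D\ne0$, the lower bound
$$\liminf_{\varepsilon\to0}\ \varepsilon^d\,\theta\big(T(\varepsilon D)\big)\ge 1/b(D)\tag{0.4}$$
is due to Hörmander [13] in case (A), to John [15] and Hörmander [13] in case (B), and is found in [5] in case (C). Hörmander conjectured that in the quadratic cases it always gives the exact asymptotics. The statement that all nonzero small data blow up is usually attributed to John.

Alinhac [3] proved that (0.4) is sharp for $\Box u=u_tu_{tt}$ in two dimensions, under the assumption

**(ND)** the maximum in (0.3) is attained at a single point, and is nondegenerate.

He then treated general equations under the same type of assumption ([4], [6]). Coefficients depending also on $u$ were considered in [9], again with a nondegeneracy assumption.

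In three dimensions, Christodoulou [8] gave a different approach, which does not need (ND). Speck [19] extended it to general equations and obtained shocks for the small multiples of any nonzero datum; see also [12]. Klainerman, Wang, Yang and Yu [17] recently proved that (0.4) is sharp for irrotational Euler flows in three dimensions, for $\varepsilon$ below a threshold depending on $D$. We therefore claim no novelty for the mere limit in case (B).

In two dimensions, shocks have been constructed for open sets of data, for instance near plane waves [20]. For small data without symmetry, the sharp results known to us all assume (ND); see the recent account in [10].

We remove (ND) in the three cases. We also obtain an error term, and a smallness threshold that does not depend on the shape of the data. These two points appear to be new in three dimensions as well. Large data, and coefficients depending on $u$, are not considered.

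## I. Results and method of proof

**1.** We assume throughout that one of (A), (B), (C) holds.

**LIFESPAN THEOREM 1.1.1.** *For every $\eta>0$ there exist $p_*$, $\delta_*>0$ and $C$, depending only on the equation, $M$ and $\eta$, with the following property. If $0<|D|_{p_*}\le\delta_*$, then $b=b(D)$ is positive, $T$ is finite, and*
$$|b\,\theta(T)-1|\le C\,b^{1/d-\eta}.\tag{1.1.1}$$
*Moreover, if $D=\varepsilon D_1+O(\varepsilon^2)$ in $C^\infty$ with $D_1\neq0$, then*
$$\varepsilon^d\,\theta(T)=1/b(D_1)+O(\varepsilon).\tag{1.1.2}$$

Thus the null conditions recalled above are necessary for the existence of even one nonzero small global solution with compactly supported data. In case (B), (1.1.2) determines $T$ up to a bounded factor.

**GEOMETRIC BLOWUP THEOREM 1.1.2.** *Let $k\ge8$. If $p_*$ is large and $\delta_*$ is small, depending also on $k$, then for the same data there exist $t_1<T$, $s_1<M$, and functions $\phi$ and $\Psi=(\Psi_0,\dots,\Psi_n)$ of class $C^k$ on $[t_1,T]\times[s_1,M]\times S^{n-1}$ with the following properties. Set $\Xi(t,s,\omega)=(t,(t+\phi)\omega)$.*

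i) *For $t<T$, $\phi_s>0$ and $(\partial u)\circ\Xi=\Psi$.*

ii) *The set $\Sigma=\{t=T,\ \phi_s=0\}$ is not empty. On it, $\phi_{st}<0$ and $\partial_s\Psi_0\ne0$.*

iii) *For $t<T$, $|\partial u|\le C|D|_{p_*}(1+t)^{-m}$. The points of $\{t=T\}$ near which $\partial^2u$ is unbounded are exactly those of $\Xi(\Sigma)$.*

iv) *For $t_1\le t<T$, both $\|\partial_t^2u(t)\|_{L^\infty}$ and $\|\partial^2u(t)\|_{L^\infty}$ lie between two positive multiples of $(T-t)^{-1}$. In case (A), for a family as in (1.1.2), these multiples are independent of $\varepsilon$.*

Without (ND), we do not assert that $\Sigma$ is a single point or that $\Xi$ has a cusp.

The second term in the expansion of the lifespan in [3] can also be obtained without (ND).

**COROLLARY 1.1.3.** *For $\Box u=u_tu_{tt}$, $n=2$, and data $\varepsilon D_1+\varepsilon^2D_2+\dots$ with $D_1\ne0$, let $R^{(1)},R^{(2)}$ be the first and second profiles of* [3]. *Then*
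$$\varepsilon T^{1/2}=\Big(\max\partial_\sigma^2\big(R^{(1)}+\varepsilon R^{(2)}\big)\Big)^{-1}+O(\varepsilon^2|\log\varepsilon|),$$
*the maximum being taken over a fixed compact neighbourhood of the set where $\partial_\sigma^2R^{(1)}$ is maximal.*

**2.** The proof has four steps, carried out in parts II to V.

*Step 1: Asymptotic analysis before blowup.* In the slow time $\tau=\varepsilon^d\theta(t)$, where $\varepsilon$ is a norm of the data, the predicted blowup time is at most a small negative power of $\varepsilon$. We can therefore afford constants that are polynomial in this time. This is the source of the uniformity in Theorem 1.1.1. At a fixed small slow time, we compare $u$ with a solution of a Burgers equation.

*Step 2: A symmetric system and its blowup.* Near the light cone, we write (0.1) as a symmetric first order system close to the Burgers equation. We then pass to characteristic coordinates, as in [3], [4].

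*Step 3: The estimate at top order.* We estimate the solution itself in these coordinates. There is no iteration, and so no free boundary to adjust, which is where (ND) enters in [3]. The good unknown is Alinhac's [2], and the weight vanishing at the final time comes from [3]. Allowing the top order energy to degenerate, and then descending, is Christodoulou's idea [8]. Shkoller and Vicol [18] use related coordinates for the Euler system. The key point here is that the good unknown satisfies a symmetric system which loses no derivatives, and whose weighted estimate only needs the Jacobian to dominate the remaining time.

*Step 4: Back to the solution.* We show that $u$ stays smooth inside the cone, so that it blows up exactly when the Jacobian vanishes.

## II. Step 1: Asymptotic analysis before blowup

**1.** *The parameters.* Fix $k\ge8$, $N=2k-2$ and $p=2k+10$. This value of $p$ leaves room for all the derivatives used below. Constants $C$ depend only on the equation, $M$ and $k$. We set
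$$\varepsilon=|D|_p,\quad f=\varepsilon^{-1}\partial_\sigma F,\quad\rho=\varepsilon\max(1,t)^{-m},$$
$$\tau=\varepsilon^d\theta(t),\quad\tau_0=\varepsilon^d/b,\quad\bar\tau=\varepsilon^d\theta(T).$$
Note that $d\tau/dt=\rho^d/2$ for $t\ge1$. We denote by $\Omega$ the rotation fields, and write $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$.

By (0.2), $f=0$ for $\sigma\ge M$, and
$$|\partial_\sigma^i\Omega^\beta f|\le C\langle\sigma\rangle^{-3/2-i},\qquad i+|\beta|\le p-3.\tag{2.1.1}$$
We shall also use the classical identity [11]
$$2\iint(\partial_\sigma F)^2\,d\sigma\, d\omega=\int(|\nabla u_0|^2+u_1^2)\,dx.\tag{2.1.2}$$
The next lemma is a quantitative form of Hörmander's observation [14, §6.5] that $b>0$.

**LEMMA II.1.** *If $D\ne0$, then $b>0$ and $C^{-1}\le\tau_0\le C(\varepsilon/|D|_0)^{C}$.*

*Proof.* Let $y=gf^d$ and $b'=b/\varepsilon^d$. Then $0\le b'\le C$ and $\partial_\sigma y\ge-b'$. For $L\ge1$ and $-L\le\sigma\le M$, integration gives
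$$y(-L,\omega)-b'(M+L)\le y(\sigma,\omega)\le b'(M+L).$$
With (2.1.1), this shows that $|y|\le C(b'L+L^{-3/2})$ everywhere. Optimizing in $L$, we get $|y|\le Cb'^{\,3/5}$.

The function $g$ is real analytic and not identically zero on the sphere. Hence $|g|^{-\vartheta}$ is integrable for some $\vartheta\in(0,1/2]$. By (2.1.2) and the Poincaré inequality,
$$(|D|_0/\varepsilon)^2\le C\iint|y|^\vartheta|g|^{-\vartheta}|f|^{2-d\vartheta}\le Cb'^{\,3\vartheta/5}.\qquad\square$$

We now set
$$\Lambda=\Lambda_0+2\tau_0,\qquad R=\Lambda^4,$$
where $\Lambda_0$ is a large constant. If $|D|_{p_*}\le1$, interpolation gives $|D|_0/\varepsilon\ge\varepsilon^{p/(p_*-p)}$. So, for any given $\eta_0>0$, Lemma II.1 shows that
$$\Lambda\le\varepsilon^{-\eta_0}\tag{2.1.3}$$
when $p_*$ is large and $\delta_*$ is small. From now on we assume (2.1.3), with $\eta_0$ and $\varepsilon$ small. Every quantity $\varepsilon\Lambda^C$ occurring below is then small. We are going to prove that
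$$|\bar\tau-\tau_0|\le\varepsilon\Lambda^C.\tag{2.1.4}$$

**2.** *An energy inequality.* We use the following standard facts [14, Chapter 6]. The solution vanishes for $\sigma\ge M$. It is unique, and can be continued, as long as $\partial u$ is small and $\partial^2u$ is bounded. Let $Z$ denote the translations, rotations, Lorentz boosts and the scaling field, and let $\bar\partial=\nabla+\omega\partial_t$. Then
$$(1+t)|\bar\partial y|+\langle\sigma\rangle|\partial y|\le C\sum|Zy|,\tag{2.2.1}$$
$$(1+t)^m\langle\sigma\rangle^{1/2}|y(t,x)|\le C\sum_{|\alpha|\le2}\|Z^\alpha y(t)\|_{L^2}.\tag{2.2.2}$$
The second is the Klainerman–Sobolev inequality.

Dividing (0.1) by $1-\gamma^{00}$, which does not change $g$, we may assume $\gamma^{00}=0$. We write
$$\gamma^0=(\gamma^{0a})_{a\ge1},\qquad c=(\delta^{ab}+\gamma^{ab})_{a,b\ge1},\qquad h=\sum\gamma^{ij}(\partial u)\hat\omega_i\hat\omega_j.$$
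Since $\partial u=-u_t\hat\omega+(0,\bar\partial u)$, we have
$$|h|\le C(|\partial u|^d+|\bar\partial u|).\tag{2.2.3}$$
Set
$$E(y)=\tfrac12\big(y_t^2+c(\nabla y,\nabla y)\big),\qquad P(y)=y_t^2\gamma^0+y_t\,c\nabla y.$$
A direct computation gives the flux through the cones $\sigma=$ constant:
$$I(y)\equiv E+\omega\cdot P=\tfrac12c(\bar\partial y,\bar\partial y)-\tfrac12hy_t^2.$$
We use Alinhac's ghost weight [5], $q(\sigma)=1+\int_{-\infty}^\sigma\langle s\rangle^{-2}ds$.

**LEMMA II.2.** *Let $l\ge6$ be even, $\sigma_0\le+\infty$, and*
$$\mathcal E(t)=\sum_{|\alpha|\le l}\int_{\sigma\le\sigma_0}q(\sigma)E(Z^\alpha u)\,dx.$$
*Assume that at time $t$, for $\sigma\le\sigma_0$ and $|\alpha|\le l/2+1$,*
$$|\partial Z^\alpha u|\le Q\rho\langle\sigma\rangle^{-1/2},\qquad|Z^\alpha u|\le Q'\rho\langle\sigma\rangle^{1/2},$$
*where $1\le Q\le Q'$ and $Q\varepsilon$ is small. Then*
$$\mathcal E'\le C\Big(Q^d\rho^d\sup_{\sigma\le\sigma_0}\langle\sigma\rangle^{-1/2}+\frac{Q'\rho}{1+t}\Big)\mathcal E+C\sum_{|\alpha|\le l}\int_{\sigma=\sigma_0}|I(Z^\alpha u)|\,dS.$$

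*Proof.* a. For $y=Z^\alpha u$, we have $\Box y-\gamma^{ij}\partial_{ij}y=\Theta_\alpha$. Here $\Theta_\alpha$ is a sum of products of a smooth function of $\partial u$, one factor $\partial^2Z^\beta u$ with $|\beta|<|\alpha|$, and at least one factor $\partial Z^{\beta'}u$. Each product contains at most $|\alpha|$ fields $Z$. Multiplying by $qy_t$, we get
$$\partial_t(qE)-\operatorname{div}(qP)+q'I=q\Big[y_t\Theta_\alpha-(\partial_i\gamma^{ij})y_t\partial_jy+\tfrac12(\partial_t\gamma^{ij})\partial_iy\,\partial_jy\Big].\tag{2.2.4}$$
Let $\mathcal N=\sum_{|\alpha|\le l}|\partial Z^\alpha u|$ and $\bar{\mathcal N}=\sum_{|\alpha|\le l}|\bar\partial Z^\alpha u|$. The bracket is at most $CQ\rho\langle\sigma\rangle^{-1/2}\mathcal N^2$, which suffices when $d=1$.

b. In case (C), the quadratic part of $\Theta_\alpha$ is a sum of forms satisfying the first null condition [14, §6.6], [5]. Each is bounded by
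$$C\big(|\bar\partial Z^{\beta'}u||\partial^2Z^\beta u|+|\partial Z^{\beta'}u||\bar\partial\partial Z^\beta u|\big).$$
Since $g_1\equiv0$, the cubic part of the other two terms in the bracket is bounded by $C(|\bar\partial\partial u||\partial y|^2+|\partial^2u||\bar\partial y||\partial y|)$. We apply (2.2.1), and the hypothesis to the factors of lower order. The bracket is then at most
$$CQ\rho\langle\sigma\rangle^{-3/2}\bar{\mathcal N}\mathcal N+C\Big(\frac{Q'\rho}{1+t}+\frac{Q^2\rho^2}{\langle\sigma\rangle}\Big)\mathcal N^2.$$
The first term is at most a small multiple of $q'\bar{\mathcal N}^2$, plus $CQ^2\rho^2\langle\sigma\rangle^{-1}\mathcal N^2$. After summing over $\alpha$, the former is absorbed by the positive part of $q'I$.

c. In all cases, $q'hy_t^2$ is controlled by (2.2.3) and (2.2.1). It remains to integrate (2.2.4) over $\sigma\le\sigma_0$. $\square$

Take $l=p$ and $\sigma_0=+\infty$. If $\mathcal E\le C\varepsilon^2$, then (2.2.2) and integration in $r$ from $\sigma=M$ give the hypothesis of the lemma with constant $Q,Q'$. For $t\geq1$ we have $\int_0^t\rho^d\le C(\tau+\varepsilon^d)$, and $\int_0^\infty\rho(1+t)^{-1}dt\le C\varepsilon$. The usual continuity argument thus gives a constant $\tau_1>0$ such that $\bar\tau>2\tau_1$ and, for $\tau\le2\tau_1$ and $|\alpha|\le p-2$,
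$$\mathcal E\le C\varepsilon^2,\qquad|\partial Z^\alpha u|\le C\rho\langle\sigma\rangle^{-1/2},\qquad|Z^\alpha u|\le C\rho\langle\sigma\rangle^{1/2}.\tag{2.2.5}$$

Let $u^L$ be the free wave with data $D$. It satisfies (2.2.5) for all times. For $|\alpha|\le p-1$, the $L^2$ norm of $\Box Z^\alpha(u-u^L)$ is at most $C\varepsilon^2(1+t)^{-1/2}$. Hence, for $\tau\le2\tau_1$ and $|\alpha|\le p-3$,
$$|Z^\alpha(u-u^L)|\le C\varepsilon(1+t)^{1/2}\rho\langle\sigma\rangle^{1/2}.\tag{2.2.6}$$

**3.** *The profile at time $\tau_1$.* Let $U^B$ solve
$$\partial_\tau U^B+g(U^B)^d\partial_\sigma U^B=0,\qquad U^B|_{\tau=0}=f.$$
We decrease the constant $\tau_1$ so that $2\tau_1|\partial_\sigma(gf^d)|\le1/2$. Then $\tau_1\le\tau_0/4$, and $U^B$ satisfies (2.1.1) for $\tau\le2\tau_1$. Let $t_1$ be the time corresponding to $\tau_1$, and let $\bar v(\sigma,\omega)$ be the value of $-u_t/\rho$ at $t=t_1$.

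**LEMMA II.3.** *On $[-3R,M]\times S^{n-1}$, $\|\bar v-U^B(\tau_1)\|_{C^{k+1}}\le\varepsilon\Lambda^C$.*

*Proof.* a. We use the coordinates $(t,\sigma,\omega)$, for $-5R\le\sigma\le M$ and $t\ge t_0=10R$. In this proof, $O(\varphi(t))$ denotes a function bounded by $\Lambda^C\varphi(t)$, together with the required derivatives along $t\partial_t,\partial_\sigma,\Omega$. These fields are combinations of the $Z$ with bounded coefficients.

Set $G=\varepsilon^{-1}r^mu$ and $G^L=\varepsilon^{-1}r^mu^L$. By (2.2.5) and (2.2.6), both are $O(1)$, and $G-G^L=O(\varepsilon t^{1/2})$. We have
$$\varepsilon^{-1}r^m\Box u=-2\partial_tG_\sigma+2\mathcal MG,\qquad2\mathcal M=\partial_t^2-r^{-2}\big(\Delta_\omega+m(1-m)\big).$$
For the Cartesian derivatives, $\partial_iu=\rho(\hat\omega_iG_\sigma+O(1/t))$ and $\partial_{ij}u=\rho(\hat\omega_i\hat\omega_jG_{\sigma\sigma}+O(1/t))$. Therefore
$$\partial_tG_\sigma+\tfrac12\rho^dgG_\sigma^dG_{\sigma\sigma}=\mathcal MG+O(\rho^{d+1}+\rho/t),\qquad\partial_tG^L_\sigma=\mathcal MG^L.$$
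Since $\mathcal MG^L=O(t^{-2})$ for all $t\geq t_0$, we get $G^L_\sigma=f+O(1/t)$.

b. The function $\tilde v=G_\sigma-G^L_\sigma+f$ thus satisfies
$$\partial_t\tilde v+\tfrac12\rho^dg\tilde v^d\tilde v_\sigma=O(\varepsilon t^{-3/2}+\rho^{d+1}).$$
The integral of the right side over $[t_0,t_1]$ is $O(\varepsilon)$. Also, $\tilde v-U^B=O(\varepsilon)$ at $t_0$.

By (2.2.5), the $(\sigma,\omega)$ derivatives of $\tilde v$ are bounded independently of $\Lambda$. In the time $\tau$, the difference $\tilde v-U^B$ therefore solves a linear transport equation with uniformly bounded coefficients, on an interval of length at most $\tau_1$. Its characteristics move by at most $C\le R$. Gronwall's lemma gives $\tilde v-U^B=O(\varepsilon)$ at $t_1$, for $\sigma\ge-3R$. Finally, $\bar v=\tilde v+O(1/t_1)$ and $1/t_1\le C\varepsilon$. $\square$

## III. Step 2: A symmetric system and its blowup

We introduce three more parameters:
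$$\mu=\varepsilon,\quad K=R^{-1},\quad H=\Lambda\qquad\text{in case (A)},$$
$$\mu=e^{-\tau_1/\varepsilon},\quad K=\Lambda^2,\quad H=e^{1/\sqrt\varepsilon}\qquad\text{in cases (B) and (C)}.$$
In parts III and IV, the notations $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le H^CY$. We have $\Lambda\lesssim1$ and $e^{KR}\lesssim1$. Any quantity which is $O(\mu)$ is at most $\varepsilon\Lambda^C$. A star $*$ denotes a smooth function of the indicated arguments whose derivatives up to order $N+2$ are $O(1)$.

**1.** *The first order system.* The vector $\partial u$ solves $\mathcal A(\partial)\partial u=0$, where
$$\mathcal A(\xi_0,\xi)=\begin{pmatrix}\xi_0-2\gamma^0\cdot\xi&-{}^t(c\xi)\\-c\xi&\xi_0c\end{pmatrix}.$$
Let $\kappa=(\rho^d/2)^{1/2}$ and $\nu=1/(t\kappa)$. For $\tau_1\le\tau\le\Lambda$, these are functions of $\tau$ of the form $\mu*$. In case (A), for instance, $\kappa=\varepsilon(2\tau)^{-1/2}$ and $\nu=\sqrt2\,\varepsilon\tau^{-3/2}$. Note that $\rho=\kappa*$.

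We define $U=(U_0,U')\in\mathbf R\times\mathbf R^n$ by
$$\partial u=\rho\,\Pi U,\qquad\Pi U=U_0\hat\omega+\kappa(0,U').\tag{3.1.1}$$
Thus $U_0=-u_t/\rho$ and $U'=\bar\partial u/(\rho\kappa)$. The field $t\partial_t$ at fixed $\sigma$ equals $\frac12\tau\partial_\tau$ in case (A), and $\frac12\varepsilon^d\partial_\tau$ otherwise. So (2.2.1) and (2.2.5) show that, on $\tau=\tau_1$ and for $\sigma\ge-3R$, all the $(\tau,\sigma,\omega)$ derivatives of $U$ up to order $N+1$ are $O(1)$.

**LEMMA III.1.** *For $\tau_1\le\tau\le\Lambda$, $\sigma\ge-4R$ and $|U|\le\Lambda$, $U$ satisfies a system*
$$A^0U_\tau+A^1U_\sigma+\sum_\Omega A^\Omega\,\Omega U=S,\tag{3.1.2}$$
*whose coefficients depend on $(\tau,\sigma,\omega,U)$. The matrices are symmetric, $A^0>0$, and for $\sigma\le M+1$,*
$$A^0=\operatorname{diag}(1,0)+\mu*,\quad A^1=\operatorname{diag}(a,-\tfrac12\mathrm{Id})+\mu*,\quad A^\Omega=\mu*,\quad S=\mu*.$$
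*Here $a=g(\omega)U_0^d+\ell(\omega)\cdot U'$, with $\ell$ smooth, and $\ell=0$ in cases (A) and (B).*

*Proof.* Insert (3.1.1) in the system and multiply by ${}^t\Pi/(2\rho\kappa^2)$. The original derivatives become
$$\partial_t=\kappa^2\partial_\tau-\partial_\sigma,\qquad\nabla=\omega\partial_\sigma+r^{-1}\sum(\Omega\omega)\Omega.$$
We call "corner" the $(0,0)$ entry of a matrix. Note that $c-\mathrm{Id}$ and $\gamma^0$ are $\rho*$.

a. We find $A^0=\frac12{}^t\Pi\operatorname{diag}(1,c)\Pi$. Its corner is $1+\rho*$, and its other entries are $\kappa*$.

b. Since $\mathcal A(\hat\omega)\hat\omega=(-h,0)$, we have exactly
$$A^1=(2\kappa^2)^{-1}\,{}^t\Pi\mathcal A(\hat\omega)\Pi=\operatorname{diag}(h/\rho^d,-c/2).$$
If $d=1$, then $h/\rho=gU_0+\rho*+\kappa U'\cdot*$. If $d=2$, then $\rho=\sqrt2\kappa$, and the part of $h$ linear in $U$ does not involve $U_0$. Hence $h/\rho^2=gU_0^2+\ell\cdot U'+\kappa*$.

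c. We have $A^\Omega=(2r\kappa^2)^{-1}\,{}^t\Pi\mathcal A(0,\Omega\omega)\Pi$. Since $\omega\cdot\Omega\omega=0$, its corner is $\rho(t\kappa^2)^{-1}*$. Its other entries are $\nu*$.

d. Finally,
$$S=-\frac1{2\rho\kappa^2}\,{}^t\Pi\Big[\mathcal A(1,0)\,\partial_t(\rho\Pi)+\frac\rho r\sum\mathcal A(0,\Omega\omega)\,\Omega\Pi\Big]U.$$
All entries of the matrix acting on $U$ are $\nu*$, except possibly the corner. As $\sum|\Omega\omega|^2=2m$, the corner is
$$\frac1{2\kappa^2}\Big[\frac mt\big(1+c(\omega,\omega)\big)-\frac1r\sum c(\Omega\omega,\Omega\omega)\Big]=\frac{m\sigma}{\kappa^2rt}+\frac\rho{t\kappa^2}*=\nu*.\qquad\square$$

**2.** *Characteristic coordinates.* For $\zeta=(\zeta_\Omega)$ with $|\zeta|\le\Lambda^2$, consider the matrix
$$B=A^1-\lambda A^0-\sum\zeta_\Omega A^\Omega.$$
For $|\lambda-a|\le1$, its lower block is $-\frac12\mathrm{Id}+\mu*$, and the Schur complement of this block is $a-\lambda+\mu*$. The complement vanishes for a unique value
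$$\lambda=\lambda(\tau,\sigma,\omega,U,\zeta)=a+\mu*.$$
For this value,
$$B\le0,\qquad B=\operatorname{diag}(0,-\tfrac12\mathrm{Id})+\mu*,\qquad Be=0\ \text{ for some }\ e=(1,0)+\mu*.\tag{3.2.1}$$

We define $\phi(\tau,s,\omega)$, for $s\ge-3R$, by the eikonal equation
$$\phi_\tau=\lambda\big(\tau,\phi,\omega,U(\tau,\phi,\omega),\Omega\phi\big),\qquad\phi|_{\tau=\tau_1}=s.\tag{3.2.2}$$
This is a first order equation on the sphere, in which $s$ is a parameter. For $\tau<\bar\tau$, its smooth solution can be continued as long as it stays bounded in $C^2$ and the arguments stay inside the above range. We set
$$\Phi(\tau,s,\omega)=(\tau,\phi,\omega),\qquad J=\phi_s,\qquad V=U\circ\Phi=(v,w).$$
For $s\ge M$, we have $\phi=s$ and $V=0$. Where $J>0$, the system (3.1.2) becomes the blowup system
$$J\mathcal T+BV_s=0,\tag{3.2.3}$$
$$\mathcal T=A^0V_\tau+\sum A^\Omega\Omega V-S,\qquad B=A^1-\phi_\tau A^0-\sum(\Omega\phi)A^\Omega.$$

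Let $\Gamma$ denote the fields $\partial_\tau,\partial_s,\Omega$. We have $\mathcal T=(v_\tau,0)+\mu*$. By (3.2.1) and (3.2.3), $e\cdot\mathcal T=0$. Using also the last $n$ rows of (3.2.3), we obtain
$$v_\tau=\mu*,\qquad\mathcal T=\mu*,\qquad w_s=\mu*,\qquad\phi_\tau=a(\omega,V)+\mu*.\tag{3.2.4}$$
Here the stars are functions of $(\tau,\omega,\phi,V,\Gamma\phi,\Gamma V)$, polynomial in the derivatives other than $\Omega\phi$.

**3.** *The induction hypothesis.* We set
$$\bar V=(\bar v(s,\omega),0),\qquad\bar\phi=s+(\tau-\tau_1)g\bar v^d,\qquad j=\partial_s(g\bar v^d).$$
The derivatives of $\bar v$ up to order $k+1$ are bounded by $C$. For $\tau_1<\tau^*<\min(\bar\tau,\Lambda)$, let
$$\mathcal D=[\tau_1,\tau^*]\times[-3R,M]\times S^{n-1},\qquad\delta=\tau^*-\tau.$$
We consider the property

**(P)** $\phi$ is smooth on $\mathcal D$, $J>0$ there, and $\|(V-\bar V,\phi-\bar\phi)\|_{C^k(\mathcal D)}\le1$.

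Under (P), $|V|\le C$ and $|\phi-s|+|\Omega\phi|\le C\Lambda$. So the arguments stay well inside the range considered above.

**LEMMA III.3.** *Assume* (P).

i) *If $i\le k$ and $\|(V,\phi)\|_{C^{i+1}}\lesssim1$, then $\|(V-\bar V,\phi-\bar\phi)\|_{C^i}\lesssim\mu$. This applies in particular to $i=k-1$.*

ii) *With $j_-=\max(-j,0)$,*
$$4J\ge\delta\max(2j_-,\Lambda^{-1})\ge\delta\Big(j_-+\frac1{2\Lambda}\Big).\tag{3.3.1}$$

*Proof.* For i), integrate (3.2.4): first the equation for $v$ from $\tau=\tau_1$, then that for $w$ from $s=M$, then that for $\phi$.

By i), $J_\tau=j+O(\mu)$. If $j\ge-1/(2\Lambda)$, then $J\ge1/4$, and ii) follows from $\delta\le\Lambda$. If $j<-1/(2\Lambda)$, then $J_\tau\le j/2$. Since $J(\tau^*)>0$, this gives $J\ge\delta j_-/2$, and ii) follows again. $\square$

On $\tau=\tau_1$, (3.2.2) shows that all derivatives of $(V,\phi)$ up to order $N+1$ are $O(1)$. By (3.2.4), the derivatives of $(V-\bar V,\phi-\bar\phi)$ up to order $k$ are $O(\mu)$ there. Hence (P) holds for $\tau^*$ close to $\tau_1$.

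## IV. Step 3: The estimate at top order

**1.** *The weighted estimate.* The following bound is uniform in $\tau^*$, however small $J$ may be.

**PROPOSITION IV.1.** *Under* (P), $\|(V,\phi)\|_{C^{k+1}(\mathcal D)}\lesssim1$.

*Proof.* a. *Notation and lower order terms.* Set $\|y\|^2=\int_{\mathcal D}\delta^4|y|^2$, and
$$X=1+\sum_{|\beta|\le N}\big(|\Gamma^\beta V|+|\Gamma^\beta\phi|\big),\qquad Y=1+\sum_{|\beta|<N}|\Gamma^\beta V|.$$
Suppose that at most $N$ fields are distributed over factors depending on $V,\phi,\Gamma V,\Gamma\phi$. Since $N=2k-2$, at most one factor carries more than $k$ derivatives of $(V,\phi)$, and the others are $O(1)$. We use this without further mention.

Integrating $\partial_\tau(\delta^{i+1}y^2)$ gives Hardy's inequality
$$\int_{\mathcal D}\delta^iy^2\lesssim\sup_{\tau=\tau_1}y^2+\int_{\mathcal D}\delta^{i+2}y_\tau^2,\qquad i=0,2,4.\tag{4.1.1}$$
For $|\beta|<N$, (3.2.4) gives $|\partial_\tau\Gamma^\beta v|+|\partial_s\Gamma^\beta w|\lesssim\mu X$. Using (4.1.1) for $v$, and integration from $s=M$ for $w$, we get
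$$\|Y\|\lesssim1+\mu\|X\|.\tag{4.1.2}$$

b. *The equation for the good unknown.* Fix a product $\Gamma^\alpha$ of $N$ fields, and set
$$\dot V=\Gamma^\alpha V,\qquad\dot\phi=\Gamma^\alpha\phi,\qquad\psi=\dot\phi/J,\qquad W=V_s/J=U_\sigma\circ\Phi,$$
$$z=(z_0,z')=\dot V-\dot\phi W=\dot V-\psi V_s,$$
$$\mathcal L=J\Big(A^0\partial_\tau+\sum A^\Omega\Omega\Big)+B\partial_s.$$
In this proof, $\equiv$ means equality up to a term which is pointwise $O(Y+\mu X+\mu|\psi|)$. We write $a_U$ for the gradient of $a$ with respect to $U$, evaluated at $V$.

Apply $\Gamma^\alpha$ to (3.2.3). Both $\mathcal T$ and $B$ are constant up to $\mu*$. So the terms of Leibniz's formula in which both factors are differentiated are $O(\mu X)$, and
$$J\,\Gamma^\alpha\mathcal T+\dot\phi_s\mathcal T+B\dot V_s+(\Gamma^\alpha B)V_s\equiv0.$$
By Lemma III.1 and the expressions in (3.2.3),
$$\Gamma^\alpha\mathcal T\equiv A^0\dot V_\tau+\sum A^\Omega\Omega\dot V,$$
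$$\Gamma^\alpha B\equiv\operatorname{diag}(a_U\cdot\dot V,0)-\dot\phi_\tau A^0-\sum(\Omega\dot\phi)A^\Omega.$$
The commutators of rotation fields are harmless here, because they are multiplied by $A^\Omega=\mu*$.

Since $\mathcal T=-BW$, the terms containing $N+1$ derivatives of $\phi$ add up to $-(\mathcal L\dot\phi)W$, where $\mathcal L\dot\phi$ is a matrix. Moreover $\mathcal L(\dot\phi W)=(\mathcal L\dot\phi)W+\dot\phi\,\mathcal LW$. Therefore
$$\mathcal Lz+\dot\phi\,\mathcal LW+\big(v_s\,a_U\cdot\dot V,\,0\big)\equiv0.$$

To compute $\mathcal LW$, differentiate (3.1.2) with respect to $\sigma$. The first derivatives of $U$, composed with $\Phi$, are $O(1/J)$, and $J\lesssim1$. Hence
$$\mathcal LW=J\Big[\Big(A^0\partial_\tau+A^1\partial_\sigma+\sum A^\Omega\Omega\Big)U_\sigma\Big]\circ\Phi=-\big(v_s\,a_U\cdot W,\,0\big)+O(\mu/J).$$
We conclude that
$$\mathcal Lz+\big(v_s\,a_U\cdot z,\,0\big)\equiv0.\tag{4.1.3}$$

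c. *The energy inequality.* Multiply (4.1.3) by $2\delta^4e^{Ks}z$ and integrate over $\mathcal D$. The boundary terms on $\tau=\tau^*$ and $s=M$ vanish. The one on $s=-3R$ is nonnegative, because $B\le0$. The one on $\tau=\tau_1$ is $O(1)$. The interior term is $\int\delta^4e^{Ks}\mathcal Q$, where
$$\mathcal Q=\frac{4J}\delta\,z\cdot A^0z-K\,z\cdot Bz-z\cdot\Big(\partial_\tau(JA^0)+\sum\Omega(JA^\Omega)+B_s\Big)z+2v_sz_0\,a_U\cdot z.$$

In the first term, we use $A^0\ge0$ and (3.3.1) before replacing $A^0$ by $\operatorname{diag}(1,0)+O(\mu)$. The matrix in the third term is $\operatorname{diag}(j,0)+O(\mu)$. Also, $v_s\,\partial a/\partial U_0=j+O(\mu)$. Thus
$$\mathcal Q\ge\Big(j_-+\frac1{2\Lambda}+j\Big)z_0^2+\frac K2|z'|^2+2v_sz_0\,\ell\cdot z'-O(\mu)|z|^2.$$
The cross term occurs only in case (C), where $K=\Lambda^2$. Since $|v_s|\le C$, it is at most $z_0^2/(4\Lambda)+C\Lambda|z'|^2$ in absolute value. In all cases, then,
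$$\mathcal Q\ge\frac{z_0^2}{8\Lambda}+\frac K8|z'|^2.$$
As $e^{\pm Ks}\lesssim1$, the Cauchy–Schwarz inequality and (4.1.2) give
$$\|z\|\lesssim1+\mu\|X\|+\mu\|\psi\|.\tag{4.1.4}$$

d. *The estimate of $\psi$.* Let $L=\partial_\tau-\sum(\partial\lambda/\partial\zeta_\Omega)\Omega$. The angular coefficients of $L$ are $O(\mu)$ in $C^1$. Differentiating (3.2.2), we get
$$L\dot\phi\equiv a_U\cdot\dot V,\qquad LJ=a_U\cdot V_s+O(\mu).$$
Hence
$$JL\psi=L\dot\phi-\psi LJ\equiv a_U\cdot z.$$
Integrating $L(\delta^5\psi^2)$ over $\mathcal D$ gives $\|\psi\|\lesssim1+\|\delta L\psi\|$. Since $\delta\lesssim J$ by (3.3.1), we obtain
$$\|\psi\|\lesssim1+\|z\|+\mu\|X\|+\mu\|\psi\|.\tag{4.1.5}$$

e. *Conclusion.* All these norms are finite, since $V,\phi$ are smooth and $J>0$ on the compact set $\mathcal D$. From (4.1.4) and (4.1.5),
$$\|z\|+\|\psi\|\lesssim1+\mu\|X\|.$$
Now $\dot V=z+\psi V_s$ and $\dot\phi=J\psi$. We sum over $\alpha$, and estimate the derivatives of order less than $N$ by (4.1.1) with $i=4$. This gives $\|X\|\lesssim1+\mu\|X\|$, hence $\|X\|\lesssim1$.

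Since $\partial_\tau$ is one of the fields $\Gamma$, (4.1.1) with $i=2$ and then $i=0$ removes the weight:
$$\|(V,\phi)\|_{H^{N-2}(\mathcal D)}\lesssim1.$$
Finally, we integrate in $\tau$ from $\tau_1$, and use the embedding $H^2\subset L^\infty$ in the $n\le3$ variables $(s,\omega)$. This bounds the $C^{N-5}$ norm, and $N-5\ge k+1$. $\square$

**2.** *Closing the induction.*

**PROPOSITION IV.2.** *Property* (P) *holds for every $\tau^*<\min(\bar\tau,\Lambda)$. On the corresponding domains,*
$$\|(V,\phi)\|_{C^{k+1}}\lesssim1,\qquad\|(V-\bar V,\phi-\bar\phi)\|_{C^k}\le\varepsilon\Lambda^C.\tag{4.2.1}$$

*Proof.* By Proposition IV.1 and Lemma III.3 i), (P) implies (4.2.1), which improves the inequality in (P).

Suppose that the supremum of the admissible $\tau^*$ is less than $\min(\bar\tau,\Lambda)$. Then $U$ is smooth beyond this time, and so is $\phi$. Hence $J$ must vanish at some point at this time. At such a point $j\le-1/(2\Lambda)$, so that $v_s\ne0$ by (4.2.1). But $V_s=J\,U_\sigma\circ\Phi=0$ there, a contradiction. $\square$

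## V. Step 4: Back to the solution

**1.** *The upper bound.* Along the characteristics of the Burgers equation, $\partial_\sigma(g(U^B)^d)=j_0/(1+\tau j_0)$, where $j_0=\partial_\sigma(gf^d)$. The minimum of $j_0$ is $-1/\tau_0$. By (2.1.1), it is attained in $|\sigma|\le C\Lambda$, well inside our strip. So Lemma II.3 and (4.2.1) give
$$\Big|\min_{s,\omega}J(\tau,s,\omega)-\frac{\tau_0-\tau}{\tau_0-\tau_1}\Big|\le\varepsilon\Lambda^C\tag{5.1.1}$$
for $\tau<\min(\bar\tau,\Lambda)$. Since $J>0$ and $\Lambda>2\tau_0$, we obtain
$$\bar\tau\le\tau_0+\varepsilon\Lambda^C<\Lambda.$$
In particular, $T$ is finite. By (4.2.1), $V$ and $\phi$ extend as $C^k$ functions up to $\tau=\bar\tau$, and (5.1.1) holds there too. The image of $\Phi$ contains the region $-2R\le\sigma\le M$.

**2.** *There is no blowup inside the cone.*

**LEMMA V.2.** *For $t_1\le t<T$ and $\sigma\le-R$, we have $|\partial u|+|\partial^2u|\le C\rho$.*

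*Proof.* a. We first show that, for $-2R\le\sigma\le-R$,
$$|\partial Z^\alpha u|\le C\rho R^{-1/2}\quad(|\alpha|\le6),\qquad|Z^\alpha u|\le\Lambda^C\rho\quad(|\alpha|\le7).\tag{5.2.1}$$
In this region, each $Z$ is a combination of $\Lambda\partial_\tau$, $R\partial_\sigma$ and $\Omega$. The coefficients are bounded, together with their $Z$ derivatives.

The solution $U^B$ is defined there by its characteristics $\sigma=s+\tau gf^d$. In the variables $(\tau/\Lambda,s/R,\omega)$, this map is smoothly close to the identity, by (2.1.1). So $U^B$ and its derivatives along the above fields are bounded by $CR^{-3/2}$.

For $s\le-R/2$ we have $J\ge1/2$, and we can invert $\Phi$. Lemma II.3 and (4.2.1) then show that $U-(U^B,0)$ is at most $\varepsilon\Lambda^C$ in $C^{k-1}$. With (3.1.1), this proves the first bound in (5.2.1).

The function $\tilde G=(u/\rho)\circ\Phi$ vanishes for $s=M$ and satisfies $\tilde G_s=J(v+\kappa\,\omega\cdot w)$. It is therefore at most $\Lambda^C$ in $C^{k-1}$. This proves the second bound.

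b. We apply Lemma II.2 with $l=6$ and $\sigma_0=-R$. By (5.2.1), (2.2.1) and (2.2.3), the time integral of the boundary term is at most
$$\varepsilon^2\int_{t_1}^T\Big(\frac{\Lambda^C}{t^2}+\frac{C\rho^d}R+\frac{\Lambda^C\rho}t\Big)dt\le\varepsilon^2\Big(\varepsilon\Lambda^C+\frac{C\Lambda}R\Big)\le\varepsilon^2.$$

By (2.2.5), $\mathcal E(t_1)\le C_0\varepsilon^2$ for a constant $C_0\ge1$. Assume that $\mathcal E\le4C_0\varepsilon^2$ up to some time. Let $\chi$ be a cutoff equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. We apply (2.2.2) to $\chi(\sigma/R)\,\partial Z^\alpha u$ for $|\alpha|\le4$, and use (5.2.1) for $\sigma\ge-2R$. This gives the first hypothesis of Lemma II.2, with $Q$ independent of $\Lambda$. Integration in $r$ from $\sigma=-R$ gives the second, with $Q'=\Lambda^C$.

The exponent in Gronwall's lemma is then at most
$$C\Lambda R^{-1/2}+\varepsilon\Lambda^C=C/\Lambda+\varepsilon\Lambda^C,$$
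which is small if $\Lambda_0$ is large. Hence $\mathcal E\le3C_0\varepsilon^2$, and by continuity this holds up to $T$. The pointwise bounds just obtained prove the lemma. $\square$

**3.** *Proof of the theorems.* By (2.2.5), (4.2.1) and Lemma V.2, $|\partial u|\le C\rho$ for all $t<T$. On the image of $\Phi$,
$$|\partial^2u|\le\Lambda^C\rho/J.\tag{5.3.1}$$
If $J$ had no zero on $\tau=\bar\tau$, then $\partial^2u$ would be bounded, and $u$ could be continued beyond $T$. So $\min J=0$ on $\tau=\bar\tau$, and (5.1.1) gives (2.1.4).

We have $b\,\theta(T)=\bar\tau/\tau_0$, $\varepsilon=(b\tau_0)^{1/d}$ and $\tau_0\ge1/C$. Thus (1.1.1) follows from (2.1.4) and (2.1.3), with $\eta_0$ small depending on $\eta$. For a family $D=\varepsilon D_1+O(\varepsilon^2)$, we have $b(D)=\varepsilon^d(b(D_1)+O(\varepsilon))$, and $\Lambda$ stays bounded. This gives (1.1.2), and Theorem 1.1.1 is proved.

For Theorem 1.1.2, we take $s_1=-3R$ and $\Psi=\rho\Pi V$, and return to the variable $t$. Point i) is clear. At a point of $\Sigma$, we have $j\le-1/(2\Lambda)$. Hence $J_\tau<0$ and $|v_s|\ge1/(C\Lambda)$ there, which is ii).

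On the line $(s,\omega)=$ constant through such a point, $J\le C(\bar\tau-\tau)$, and
$$u_{tt}=\rho\Big((1+\kappa^2\phi_\tau)\frac{v_s}J-\kappa^2v_\tau+\frac mtv\Big).$$
So $|u_{tt}|\ge\Lambda^{-C}\rho/(\bar\tau-\tau)$ on this line. On the other hand, (3.3.1) with $\tau^*\to\bar\tau$, (5.3.1) and Lemma V.2 give $|\partial^2u|\le\Lambda^C\rho/(\bar\tau-\tau)$ everywhere. This proves iv); in case (A), note that
$$\frac\rho{\bar\tau-\tau}=\frac1{\sqrt t\,(\sqrt T-\sqrt t)}.$$
The lower bound also shows that $\partial^2u$ is unbounded near each point of $\Xi(\Sigma)$. By (5.3.1) and Lemma V.2, it is bounded near every other point of $\{t=T\}$. This proves iii). $\square$

**4.** *Proof of Corollary 1.1.3.* Here $g=-1$ and $\Lambda$ is bounded. The estimates above only require $|D|_p\le C\varepsilon$, so we may take for $\varepsilon$ the parameter of the family.

By (4.2.1), $w=O(\varepsilon)$. The proof of Lemma III.1 then shows that the corners of $A^0,A^1,A^\Omega$ equal $1,\ gv,\ 0$ up to $O(\varepsilon^2)$, and that the first component of $S$ is $O(\varepsilon^2)$. The remaining entries of their first rows are $O(\varepsilon)$. The Schur complement and the relation $e\cdot\mathcal T=0$ give, in $C^1$,
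$$\phi_\tau=gv+O(\varepsilon^2),\qquad v_\tau=O(\varepsilon^2).$$
Hence $J=1+(\tau-\tau_1)j+O(\varepsilon^2)$, and
$$\bar\tau=\tau_1+1/\max\partial_s\bar v+O(\varepsilon^2).$$

We now quote the expansion of [1], as recalled in [3, parts I, II and V.2]. It concerns times far from blowup and does not use (ND). At $\tau=\tau_1$, on any fixed strip and with any fixed number of derivatives,
$$\varepsilon^{-1}r^{1/2}u=G^a+O(\varepsilon^2|\log\varepsilon|),$$
where $\partial_\tau G^a=\frac12(\partial_\sigma G^a)^2$ and $G^a|_{\tau=0}=R^{(1)}+\varepsilon R^{(2)}$.

It follows that $\bar v=\partial_\sigma G^a+O(\varepsilon^2|\log\varepsilon|)$ in $C^1$. Along the characteristics of the equation for $G^a$, the quantity $\tau+1/\partial^2_\sigma G^a$ is constant. The corollary follows. $\square$
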